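\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Spectral measures and transport for Thue--Morse]{On the spectral measures and the quantum dynamics of the Thue--Morse Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

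\begin{abstract}
At every nonzero coupling, the density of states of the Thue--Morse Hamiltonian has exact dimension one, and so do the spectral measures for almost every potential in the hull. All time-averaged transport exponents equal one for every potential in the hull. For the symmetric Thue--Morse sequence itself, however, the spectral measure has dimension zero, and up to time $T$ all but a vanishing part of a wave packet stays within distance about $(\ln T)^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be the substitution $a\mapsto ab$, $b\mapsto ba$, with fixed point $u=u_1u_2\cdots=abba\cdots$. We identify $a$ with $1$ and $b$ with $-1$. The {\it hull} $\Omega$ consists of the two-sided sequences all of whose finite subwords occur in $u$. The shift on $\Omega$ is minimal and has a unique invariant probability measure, to which ``almost every $\omega$'' refers. A distinguished element of $\Omega$ is the symmetric sequence $w$ given by $w(j)=w(1-j)=u_j$, $j\ge1$. Throughout the paper we fix a coupling $\lambda\ne0$ and consider on $\ell^2(\Z)$ the {\it Thue--Morse Hamiltonians}
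$$
(H_\omega\psi)(j)=\psi(j+1)+\psi(j-1)+\lambda\omega(j)\psi(j),\qquad \omega\in\Omega .
$$
They have a common spectrum $\Sigma$, of zero Lebesgue measure \cite{AP,B,BG}. Let $\mu_{\omega,\psi}$ be the spectral measure of a vector $\psi$. It is absolutely continuous with respect to $\mu_\omega:=\mu_{\omega,\delta_0}+\mu_{\omega,\delta_1}$. The {\it density of states} $\nu$ is the average of $\mu_{\omega,\delta_0}$ over $\omega$, and $N(E):=\nu((-\infty,E])$ is continuous. A main reason to study the dimension of $\Sigma$ is its link with the spreading of wave packets. That link goes through the measures $\mu_{\omega,\psi}$ \cite{L}, and the size of $\Sigma$ only bounds their dimensions from above. What are the dimensions of these measures, and how fast does a wave packet actually move?

For a periodic potential the spectral measures are absolutely continuous and the motion is ballistic. Among substitution potentials, the best understood is the Fibonacci potential. There the H\"older exponent of $N$, the dimension of $\nu$, the dimension of the spectrum and the upper transport exponent are four different positive numbers, and each decays like $1/\ln|\lambda|$ at large coupling \cite{DGY}. This theory rests on the hyperbolicity of the trace map.

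The Thue--Morse trace map is not hyperbolic, and much less is known. Liu and Qu \cite{LQ} found a positive lower bound for $\dim_H\Sigma$ that does not depend on $\lambda$. Recently Liu and Lv \cite{LL} proved that $\dim_H\Sigma=1$. Both papers construct Cantor subsets of $\Sigma$, and neither estimates $\nu$ or $\mu_\omega$. Damanik and Tcheremchantsev \cite{DT} showed that the $p$-th moment of the position grows with exponent at least $p-1$. The operator $H_w$ has no eigenvalues \cite{DP,HKS}. Liu, Qu and Yao \cite{LQY} found three dense subsets of $\Sigma$ on which $\mu_w$ has different local behavior. They left open the problem of which set carries $\mu_w$.

To state our results we need some notation. The lower and upper {\it local dimensions} of a measure $\mu$ at $E$ are the lower and upper limits of $\ln\mu([E-r,E+r])/\ln r$ as $r\to0$. If both equal $s$ for $\mu$-a.e.\ $E$, then $\mu$ has {\it exact dimension} $s$. The transfer matrix of a word $v=v_1\cdots v_k$ is
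$$
\tau_E(v)=\tau_E(v_k)\cdots\tau_E(v_1),\qquad
\tau_E(v_j)=\begin{bmatrix}E-\lambda v_j&-1\\1&0\end{bmatrix}.
$$
Let $\Lambda(E,L)$ be the maximum of $\|\tau_E(v)\|$ over all subwords $v$ of $u$ of length at most $L$, including the empty word. We write $\langle f\rangle_T=\frac2T\int_0^\infty e^{-2s/T}f(s)\,ds$ and
$$
P_{\omega,\psi}(L,T)=\sum_{|j|\ge L}\big\langle|(e^{-isH_\omega}\psi)(j)|^2\big\rangle_T,\qquad
X_{\omega,p}(T)=\sum_{j}|j|^p\big\langle|(e^{-isH_\omega}\delta_0)(j)|^2\big\rangle_T .
$$

\begin{thm}\label{thm-dim}
1) For $\nu$-a.e.\ $E$ and every $\varepsilon>0$,
$$\ln\Lambda(E,L)=O\big((\ln L)^{1/2+\varepsilon}\big)\qquad(L\to\infty).$$

2) The density of states $\nu$ has exact dimension one.

3) For almost every $\omega$ and every unit vector $\psi$, the measure $\mu_{\omega,\psi}$ has exact dimension one, and $P_{\omega,\psi}(T^\kappa,T)\to1$ as $T\to\infty$ for every $\kappa<1$.
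\end{thm}

\begin{thm}\label{thm-transport}
There is $c>0$ such that for every $\varepsilon>0$, all large $T$ and all $\omega\in\Omega$,
$$P_{\omega,\delta_0}(cT,T)\ge(\ln T)^{-1/2-\varepsilon}.$$
Consequently, for every $\omega\in\Omega$ and every $p>0$,
$$\lim_{T\to\infty}\frac{\ln X_{\omega,p}(T)}{p\ln T}=1.$$
\end{thm}

The words ``almost every'' in Theorem \ref{thm-dim} cannot be removed. The potential $w$ of \cite{LQ,LQY} lies at the opposite extreme. Let $h_n(E)=\operatorname{tr}\tau_E(\sigma^n(a))$ be the {\it trace polynomials}. As in \cite{LQY}, let $\Sigma_{II}$ be the set of $E$ such that $|h_n(E)|\le2<|h_{n+1}(E)|$ for all large even $n$.

\begin{thm}\label{thm-w}
1) The measure $\mu_w$ is carried by a countable union of compact subsets of $\Sigma_{II}$, each of which can be covered by $O((\ln r)^2)$ intervals of length $r$ as $r\to0$. In particular $\mu_w$ has exact dimension zero.

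2) If $L(T)/(\ln T)^2\to\infty$, then for every $\psi\in\ell^2(\Z)$,
$$\lim_{T\to\infty}\ \sup_{|s|\le T}\ \sum_{|j|>L(T)}|(e^{-isH_w}\psi)(j)|^2=0.$$
\end{thm}

\begin{cor}\label{cor}
1) For all $\omega$ in a dense $G_\delta$ subset of $\Omega$, the measure $\mu_\omega$ has lower local dimension $0$ and upper local dimension $1$ at $\mu_\omega$-a.e.\ energy.

2) There is $C>1$ such that for all small $r>0$,
$$C^{-1}(\ln r)^{-2}\le\sup_E\nu([E-r,E+r])\le C(\ln r)^{-2}.$$
In particular $N$ is not H\"older continuous.
\end{cor}

\begin{rem}
1. The four numbers mentioned above for the Fibonacci model are thus $0,1,1,1$ for the Thue--Morse model, at every nonzero coupling. Theorem \ref{thm-dim} contains the result $\dim_H\Sigma=1$ of \cite{LL}.

2. Theorem \ref{thm-w} solves the problem of \cite{LQY}. That paper already shows $\dim_H\Sigma_{II}=0$; the new point is that $\Sigma_{II}$ has full spectral measure.

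3. Theorems \ref{thm-transport} and \ref{thm-w} both apply to $w$. Its moments are produced by a fast part of the wave packet whose mass tends to zero very slowly.

4. We expect the exponent $1/2$ in Theorems \ref{thm-dim} and \ref{thm-transport} to be sharp, but we do not prove this.
\end{rem}

Let us explain the method. The trace polynomials satisfy \cite{AP,B}
\begin{equation}\label{trace}
h_1=E^2-\lambda^2-2,\qquad h_2=(E^2-\lambda^2)^2-4E^2+2,\qquad h_{n+2}=h_n^2(h_{n+1}-2)+2
\end{equation}
for $n\ge1$, and it is known (see \cite{LQ,LQY}) that
\begin{equation}\label{spec}
\min\{|h_n(E)|,|h_{n+1}(E)|\}\le2\qquad(E\in\Sigma,\ n\ge1).
\end{equation}
Liu and Qu discovered that near a zero of one trace polynomial, the later ones look like cosines after rescaling. Liu and Lv observed that the deviation from the cosine, while it is small, is governed by Birkhoff sums of $\ln|2\sin\pi t|$ over the doubling map. We use both ideas, but we have to follow typical orbits, including the times at which the deviation is large.

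For this we write the transfer matrices of $\sigma^n(a)$ and $\sigma^n(b)$ as maps $z\mapsto\alpha_nz\pm\beta_n\bar z$ of the complex plane. The main new tool is the inequality
$$\operatorname{Re}\big(\alpha_ne^{-i2^n\pi t}\big)\ge1,\qquad t=1-N(E),$$
which needs no smallness assumption. Under $\nu$ the variable $t$ is exactly uniform, so no distortion estimates are required. The inequality implies that the signs of $h_2,h_3,\dots$ are independent fair coin tosses, and this controls the periods in which $|\beta_n|$ is large. When $|\beta_n|$ is small, it lets us bound $\ln|\beta_n|$ by a martingale, which may stay low for a long time. A renewal argument then shows that $\beta_k$ is negligible at all but about $\sqrt n$ of the first $n$ levels. Theorem \ref{thm-w} comes from the same normal form. We show that a subordinate solution for $w$ can exist only if $|\beta_n|\to\infty$.

Section \ref{sec-main} states four lemmas and derives Theorems \ref{thm-dim} and \ref{thm-transport} from them. The three deterministic lemmas are proved in Section \ref{sec-det}, and the probabilistic one in Section \ref{sec-prob}. Theorem \ref{thm-w} and Corollary \ref{cor} are proved in Section \ref{sec-w}. The letters $c,C$ denote positive constants which depend only on $\lambda$ and on any parameters shown as subscripts.

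\section{Normal form, rotation, proof of Theorems \ref{thm-dim} and \ref{thm-transport}}\label{sec-main}

\subsection{Normal form and rotation}\

Write $A_n=\tau_E(\sigma^n(a))$ and $B_n=\tau_E(\sigma^n(b))$, so that $A_{n+1}=B_nA_n$ and $B_{n+1}=A_nB_n$. Let
$$
\cO=\{E\in\R:h_2(E)<2\}=\big\{E:\sqrt{1+\lambda^2}-1<|E|<\sqrt{1+\lambda^2}+1\big\}.
$$
The four points of $\partial\cO$ are simple zeros of $h_2-2$. Since $h_2=h_1^2-2-4\lambda^2$, the inequality $h_2>2$ implies $h_1\ne0$ and then $h_3>2$. Hence $\Sigma\subset\overline\cO$ by \eqref{spec}.

\begin{lem}\label{lem-normal}
For each $E\in\cO$ there is an orientation preserving linear identification of $\R^2$ with $\C$ in which, for all $n\ge1$,
$$A_nz=\alpha_nz+\beta_n\bar z,\qquad B_nz=\alpha_nz-\beta_n\bar z,\qquad|\alpha_n|^2-|\beta_n|^2=1.$$
Writing $\alpha_n=x_n+iy_n$, we have $h_n=2x_n$, $\beta_1=\lambda$ and
\begin{equation}\label{rec}
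x_{n+1}=1-2y_n^2,\qquad y_{n+1}=2x_ny_n,\qquad\beta_{n+1}=2iy_n\beta_n .
\end{equation}
Put $\rho_n=\arsinh|\beta_n|$ and $S_n=\rho_1+\dots+\rho_n$. Then
\begin{equation}\label{Lambda}
\Lambda(E,2^n)\le C|y_1|^{-1}e^{2S_n}.
\end{equation}
\end{lem}

From now on we write
$$t=t(E)=1-N(E),\qquad\theta_n=2^n\pi t .$$

\begin{lem}\label{lem-rot}
For all $E\in\cO$ and $n\ge1$,
\begin{equation}\label{key}
x_n\cos\theta_n+y_n\sin\theta_n\ge1 .
\end{equation}
Consequently
\begin{equation}\label{close}
|\alpha_n-e^{i\theta_n}|\le|\beta_n|\qquad\text{and}\qquad|e^{i\theta_2}-1|\le C|y_1| .
\end{equation}
\end{lem}

\subsection{Growth of transfer matrices and consequences}\

The next lemma is the core of the proof.

\begin{lem}\label{lem-growth}
Let $\varepsilon>0$.

1) $S_n(E)=O(n^{1/2+\varepsilon})$ for $\nu$-a.e.\ $E$.

2) For all large $n$, the set
$$F_n=\{E\in\Sigma\cap\cO:\ 1/4\le t(E)\le3/8,\ \ S_n(E)\le3\arsinh|\lambda|+5\}$$
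satisfies $\nu(F_n)\ge n^{-1/2-\varepsilon}$.
\end{lem}

To pass from transfer matrices to measures and dynamics we use the following variant of the argument of \cite[Section 2]{DT}.

\begin{lem}\label{lem-green}
Let $\omega\in\Omega$, $E\in\Sigma$, $0<r<1$ and $\Lambda\ge\Lambda(E,1/r)$. Then
\begin{equation}\label{mass}
\mu_\omega([E-r,E+r])\le C\Lambda^3r,\qquad\nu([E-r,E+r])\le C\Lambda^3r .
\end{equation}
If moreover $2\Lambda r\le1$ and $E'\in[E-r,E+r]$, then $G=(H_\omega-E'-ir)^{-1}\delta_0$ satisfies
\begin{equation}\label{far}
r\sum_{|j|\ge1/(8\Lambda r)}|G(j)|^2\ge c\Lambda^{-3}(1+|G(0)|^2).
\end{equation}
\end{lem}

\subsection{Proof of Theorem \ref{thm-dim}}\

Part 1) follows from Lemma \ref{lem-growth} 1) and \eqref{Lambda}, by letting $\varepsilon$ run through a sequence tending to $0$.

Let $\mathcal G$ be the Borel set of $E\in\Sigma$ with $\ln\Lambda(E,L)=o(\ln L)$. Then $\nu(\R\setminus\mathcal G)=0$. Since $2\nu$ is the average of $\mu_\omega$, also $\mu_\omega(\R\setminus\mathcal G)=0$ for almost every $\omega$. Fix such an $\omega$. By \eqref{mass}, the lower local dimensions of $\nu$ and $\mu_\omega$ are at least $1$ on $\mathcal G$. The upper local dimension of a finite measure on $\R$ is at most $1$ almost everywhere (see \cite[Chapter 10]{F} for the facts on local dimensions that we use). Hence $\nu$ and $\mu_\omega$ have exact dimension one. So does $\mu_{\omega,\psi}\ll\mu_\omega$, by the differentiation theorem for measures.

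Let $0<\kappa<\kappa'<1$. The sets
$$Y_k=\{E:\mu_{\omega,\psi}([E-r,E+r])\le kr^{\kappa'}\text{ for all }r>0\}$$
increase to a set of full $\mu_{\omega,\psi}$-measure. Thus $\psi_k=\chi_{Y_k}(H_\omega)\psi$ tends to $\psi$, and $\mu_{\omega,\psi_k}(I)\le k|I|^{\kappa'}$ for every interval $I$. For a vector with this property, the Strichartz--Last estimate \cite[Section 3]{L} says that $\frac1T\int_0^T|(e^{-isH_\omega}\psi_k)(j)|^2ds=O(T^{-\kappa'})$ uniformly in $j$. The same bound for $\langle\cdot\rangle_T$ follows by integration by parts. So the averaged mass of $e^{-isH_\omega}\psi_k$ in $\{|j|<T^\kappa\}$ is $O(T^{\kappa-\kappa'})$. Letting $T\to\infty$ and then $k\to\infty$ completes the proof.
\hfill$\Box$

\subsection{Proof of Theorem \ref{thm-transport}}\

Let $T$ be large, $r=1/T$ and $n=\lceil\log_2T\rceil$. On $F_n$ we have $\theta_2\in[\pi,3\pi/2]$, so $|y_1|\ge c$ by \eqref{close}. By \eqref{Lambda} there is $\Lambda_0$, depending only on $\lambda$, such that $\Lambda(E,T)\le\Lambda_0$ for all $E\in F_n$.

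Let $W$ be the $r$-neighborhood of $F_n$. Take a maximal $r$-separated subset of $F_n$, and let $k$ be its cardinality. Then $|W|\ge kr$, while $\nu(F_n)\le Ckr$ by \eqref{mass}. Hence $|W|\ge c\,\nu(F_n)$. By Parseval's identity, \eqref{far} and Lemma \ref{lem-growth} 2),
\begin{align*}
P_{\omega,\delta_0}\Big(\frac{T}{8\Lambda_0},T\Big)
&=\frac r\pi\int_\R\ \sum_{|j|\ge T/(8\Lambda_0)}\big|\big((H_\omega-E'-ir)^{-1}\delta_0\big)(j)\big|^2dE'\\
&\ge c|W|\ge c\,n^{-1/2-\varepsilon/2}.
\end{align*}
This proves the first assertion. It implies $X_{\omega,p}(T)\ge(cT)^p(\ln T)^{-1/2-\varepsilon}$. The general ballistic bound $X_{\omega,p}(T)\le C_pT^p$ for $T\ge1$ gives the second assertion.
\hfill$\Box$

\section{Proof of Lemmas \ref{lem-normal}, \ref{lem-rot} and \ref{lem-green}}\label{sec-det}

\subsection{Proof of Lemma \ref{lem-normal}}\

Related identities for $A_n-B_n$ were used in \cite{DP,LQY}. Put $d=(E^2-\lambda^2)/2$. On $\cO$ we have $|d|<|E|$. Define
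$$
y_1=\operatorname{sgn}(E)\sqrt{E^2-d^2},\qquad
J=\frac1{y_1}\begin{bmatrix}d&-E\\E&-d\end{bmatrix},\qquad
U=\begin{bmatrix}0&-1\\-1&0\end{bmatrix}.
$$
Direct multiplication gives $J^2=-I$, $JU=-UJ$ and
$$A_1=(d-1)I+y_1J+\lambda U,\qquad B_1=(d-1)I+y_1J-\lambda U .$$
The quadratic form
\begin{equation}\label{form}
\det(v,Jv)=y_1^{-1}\big(E(v_1^2+v_2^2)-2dv_1v_2\big),\qquad v\in\R^2,
\end{equation}
has the positive eigenvalues $(E\pm d)/y_1$, whose product is $1$. Let $f=(1,-1)^t$. Then $(f,Jf)$ is a positively oriented basis, $Uf=f$ and $UJf=-Jf$. Identify $f$ with $1$ and $Jf$ with $i$. Then $J$ is multiplication by $i$ and $U$ is complex conjugation. This gives the normal form for $n=1$. If it holds for $n$, then
$$B_nA_nz=(\alpha_n^2-|\beta_n|^2)z+(\alpha_n-\bar\alpha_n)\beta_n\bar z,$$
and $A_nB_n$ is obtained by changing the sign of $\beta_n$. Since $|\alpha_n|^2-|\beta_n|^2=\det A_n=1$, we get the normal form for $n+1$ and \eqref{rec}. The trace of $A_n$ is $2x_n$.

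As operators on $\C$, both $A_n$ and $B_n$ have norm $|\alpha_n|+|\beta_n|=e^{\rho_n}$. Since $|z|^2$ is proportional to \eqref{form}, returning to the Euclidean norm multiplies operator norms by at most $(|E|+|d|)/|y_1|\le C/|y_1|$. Split an integer interval of length at most $2^n$ into maximal intervals of the form $(j2^k,(j+1)2^k]$. Each length $2^k$ occurs at most twice, and length $1$ occurs only at the ends. On such an interval $u$ reads $\sigma^k(a)$ or $\sigma^k(b)$. Multiplying the blocks with $k\ge1$ in the complex coordinate, we obtain \eqref{Lambda}.
\hfill$\Box$

\subsection{Proof of Lemma \ref{lem-rot}}\

A matrix in ${\rm SL}(2,\R)$ acts on the circle $\R/2\pi\Z$ of rays. Lift the action of $\left[\begin{smallmatrix}s&-1\\1&0\end{smallmatrix}\right]$ to $\R$, continuously in $s$, so that for $s=0$ it is the translation by $\pi/2$. By composition we get a lift $\tilde\tau_E(v)$ for every word $v$. The relation between the rotation number and the density of states \cite{DS} is
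\begin{equation}\label{sturm}
\lim_{k\to\infty}\frac1k\,\tilde\tau_E(u_1\cdots u_k)(0)=\pi(1-N(E)).
\end{equation}
Conjugate all these lifts by a lift of the identification in Lemma \ref{lem-normal}. This changes displacements by a bounded amount, so \eqref{sturm} still holds.

By the normal form, the lifts of $A_n$ and $B_n$ are
$$
\tilde A_n(s)=s+\varphi+\operatorname{Arg}\Big(1+\frac{\beta_n}{\alpha_n}e^{-2is}\Big),\qquad
\tilde B_n(s)=s+\varphi'+\operatorname{Arg}\Big(1-\frac{\beta_n}{\alpha_n}e^{-2is}\Big),
$$
where $\varphi$ and $\varphi'$ are two values of $\arg\alpha_n$. The principal arguments in these formulas are bounded in modulus by
$$\zeta:=\arcsin|\beta_n/\alpha_n|=\arccos(1/|\alpha_n|)<\pi/2 .$$
The maps $\tilde A_n=\tilde B_{n-1}\tilde A_{n-1}$ and $\tilde B_n=\tilde A_{n-1}\tilde B_{n-1}$ are conjugate, so they have the same translation number. That number is within $\zeta$ of both $\varphi$ and $\varphi'$. Since $\varphi-\varphi'\in2\pi\Z$, we get $\varphi=\varphi'$.

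It follows that any composition of $k$ maps from $\{\tilde A_n,\tilde B_n\}$ has displacement within $k\zeta$ of $k\varphi$. As $u$ is a concatenation of the words $\sigma^n(a)$ and $\sigma^n(b)$, \eqref{sturm} gives $|\theta_n-\varphi|\le\zeta$. Thus $|\alpha_n|\cos(\theta_n-\varphi)\ge1$, which is \eqref{key}.

By \eqref{key}, $|\alpha_n-e^{i\theta_n}|^2\le|\alpha_n|^2-1=|\beta_n|^2$. Finally $\alpha_2-1=2iy_1\alpha_1$, so $|e^{i\theta_2}-1|\le2|y_1|(|\beta_1|+|\alpha_1|)\le C|y_1|$.
\hfill$\Box$

\subsection{Proof of Lemma \ref{lem-green}}\

Expanding a product of one-step matrices in powers of $z-E$, we see that for $z\in\C$ and a subword $v$ of $u$ of length at most $\ell$,
\begin{equation}\label{perturb}
\|\tau_z(v)\|\le\Lambda(E,\ell)\big(1+\Lambda(E,\ell)|z-E|\big)^\ell .
\end{equation}
Assume $2\Lambda r\le1$. Take $z=E'+ir$ and $\ell=\lfloor1/(2\Lambda r)\rfloor\ge1/(4\Lambda r)$. Since $|z-E|\le2r$, we have $\|\tau_z(v)^{-1}\|=\|\tau_z(v)\|\le e\Lambda$ for all such $v$.

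The equation $G(1)+G(-1)+(\lambda\omega(0)-z)G(0)=1$ gives
$$\Gamma:=|G(-1)|^2+|G(0)|^2+|G(1)|^2\ge c(1+|G(0)|^2).$$
At all other sites $G$ solves the eigenvalue equation with energy $z$. Hence for $1\le j\le\ell$,
$$|G(j)|^2+|G(j+1)|^2+|G(-j)|^2+|G(-j-1)|^2\ge(e\Lambda)^{-2}\Gamma .$$
Summing over the at least $\ell/2$ integers $j\in[\ell/2,\ell]$ yields \eqref{far}.

The left side of \eqref{far} is at most $r\|G\|^2=\operatorname{Im}G(0)\le|G(0)|$. Therefore $|G(0)|\le C\Lambda^3$. Taking $E'=E$, we get
$$\mu_{\omega,\delta_0}([E-r,E+r])\le2r\operatorname{Im}G(0)\le C\Lambda^3r.$$
If $2\Lambda r>1$, the bound by $C\Lambda^3r$ is trivial. It is uniform in $\omega$, so shifting and averaging give \eqref{mass}.
\hfill$\Box$

\section{Proof of Lemma \ref{lem-growth}}\label{sec-prob}

We regard $(\Sigma,\nu)$ as a probability space, and write $\PP$ and $\EE$ for probability and expectation. Since $N$ is continuous, $t$ is uniformly distributed on $[0,1]$. Its binary digits, $t=0.\xi_1\xi_2\cdots$, are therefore independent fair bits. Let $\cF_k$ be the $\sigma$-algebra generated by $\xi_1,\dots,\xi_k$. Call $E$ {\it regular} if $E\in\Sigma\cap\cO$ and $t$ is not a dyadic rational. Almost every $E$ is regular. By \eqref{rec} and \eqref{spec}, on $\Sigma\cap\cO$ we have
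\begin{equation}\label{constraint}
x_n\le1\quad\text{and}\quad\max\{x_n,x_{n+1}\}\ge-1\qquad(n\ge2).
\end{equation}

\subsection{Reading the orbit from the digits}

\begin{lem}\label{lem-sign}
Let $E$ be regular and $n\ge2$. Then $x_n>0$ if $\xi_n=\xi_{n+1}$, and $x_n<0$ otherwise.
\end{lem}

\begin{proof}
No $\sin\theta_k$ vanishes. No $y_k$ vanishes either, since otherwise $\alpha_{k+1}=1$, and \eqref{key} would give $\cos\theta_{k+1}=1$. By \eqref{rec},
\begin{equation}\label{signs}
y_{n+1}\sin\theta_{n+1}=4(x_n\cos\theta_n)(y_n\sin\theta_n).
\end{equation}
Suppose that $y_n\sin\theta_n<0$. Then $x_n\cos\theta_n>1$ by \eqref{key}, so $x_n<-1$ by \eqref{constraint}. By \eqref{signs} also $y_{n+1}\sin\theta_{n+1}<0$, and in the same way $x_{n+1}<-1$. This contradicts \eqref{constraint}. Hence $y_n\sin\theta_n>0$ for all $n\ge2$, and \eqref{signs} gives $x_n\cos\theta_n>0$. Since $\theta_n/2\pi\equiv0.\xi_n\xi_{n+1}\cdots\pmod 1$, we have $\cos\theta_n>0$ exactly when $\xi_n=\xi_{n+1}$.
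\end{proof}

For $k\ge1$ let $Z_k$ be the supremum of the $j\ge0$ such that $\xi_{k+2i-1}\ne\xi_{k+2i}$ for all $1\le i\le j$. It is independent of $\cF_k$, and $\PP(Z_k\ge j)=2^{-j}$. These variables control the periods in which $|\beta_n|$ is large.

\begin{lem}\label{lem-large}
1) For $E\in\Sigma\cap\cO$, $k\ge1$ and $j\ge0$, we have $\rho_{k+j}\le2^{(j+1)/2}(\rho_k+2)$.

2) If $E$ is regular, $k,\ell\ge1$ and $|\beta_{k+1}|,\dots,|\beta_{k+\ell}|>1$, then
$$\rho_{k+1}+\dots+\rho_{k+\ell}\le5(\rho_k+2)\big(2^{Z_k}+2^{Z_{k+1}}\big).$$
\end{lem}

\begin{proof}
1) We have $|\beta_{n+1}|\le2|\alpha_n||\beta_n|=\sinh2\rho_n$, that is,
\begin{equation}\label{double}
\rho_{n+1}\le2\rho_n .
\end{equation}
If $|y_n|\le1$, then $|\beta_{n+1}|\le2|\beta_n|$, so $\rho_{n+1}\le\rho_n+\ln2$. By \eqref{rec} and \eqref{constraint}, one of $|y_n|,|y_{n+1}|$ is at most $1$ for each $n\ge1$. Hence $\rho_{n+2}\le2\rho_n+2\ln2$, and so $\rho_{n+2}+2\le2(\rho_n+2)$. Together with \eqref{double} this gives 1).

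2) Let $k+1\le n\le k+\ell$. If both $x_n$ and $x_{n+1}$ were at least $-1$, we would have $x_n^2\le1$ and $y_n^2\le1$, hence $|\beta_n|\le1$. So exactly one of them is less than $-1$. Thus every second term of $x_{k+1},\dots,x_{k+\ell+1}$ is negative, starting from the first term or from the second. By Lemma \ref{lem-sign}, $\max\{Z_k,Z_{k+1}\}\ge\ell/2$. By 1), the sum is at most $5(\rho_k+2)2^{\ell/2}$.
\end{proof}

A run of zeros makes $\beta$ very small, whatever happened before. This is a version of the cosine approximation of \cite{LQ}; a similar estimate for nested bands appears in \cite{LL}.

\begin{lem}\label{lem-run}
Let $E$ be regular, $l\ge11$, $m\ge l+2$ and $\xi_{m-l}=\dots=\xi_m=0$. Then
$$|\beta_m|\le2^{-l^2/8}\qquad\text{and}\qquad\sum_{j=m-l}^{m-1}|\beta_j|\le4 .$$
\end{lem}

\begin{proof}
For $m-l\le j\le m-1$ we have $0<x_j\le1$ by Lemma \ref{lem-sign}, and hence $|\beta_j|\le|y_j|$. For $m-l\le j\le m-2$, the inequality $x_{j+1}>0$ gives $y_j^2<1/2$. Then $x_j^2>1/2$ because $|\alpha_j|\ge1$, and so $|y_{j+1}|\ge\sqrt2|y_j|$. It follows that
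$$|y_j|\le2^{-(m-1-j)/2}\quad(m-l\le j\le m-2),\qquad|y_{m-1}|\le\sqrt2 .$$
Summing these bounds gives the second claim. Multiplying them gives
$$|\beta_m|=|\beta_{m-l}|\prod_{j=m-l}^{m-1}2|y_j|\le2^{l+1/2-l(l-1)/4}\le2^{-l^2/8}.\qedhere$$
\end{proof}

\subsection{A martingale}\

Let $g(s)=\ln|2\sin\pi s|$ and $g_j=g(2^jt)=\ln|2\sin\theta_j|$. Define
$$M_k(t)=\sum_{j=0}^{k-1}\EE(g_j\mid\cF_k),\qquad M_0=0 .$$
The $j$-th term is the mean of $g$ over the dyadic interval of length $2^{j-k}$ that contains $2^jt\bmod1$. Since $\int_0^1g=0$, we have $\EE(g_k\mid\cF_k)=0$, and so $(M_k)$ is a martingale. Put
$$R(t)=\inf\{k\ge1:M_k(t)\ge1\},\qquad R_m=R(2^mt\bmod1),\qquad p_n=\PP(R>n).$$

\begin{lem}\label{lem-survive}
For every $\varepsilon>0$ and $n\ge1$ we have $p_n\ge c_\varepsilon n^{-1/2-\varepsilon}$.
\end{lem}

\begin{proof}
Fix $q\ge2$. Since $|g'(s)|\le1/\dist(s,\Z)$, the oscillation of $g$ on a dyadic interval of length $2^{-i}$ at distance $j2^{-i}$ from $\Z$ is at most $1/j$ for $j\ge1$. On the two intervals that touch $\Z$, the function $g$ differs from $\ln\dist(\cdot,\Z)$ by a bounded amount. By scaling, the mean of $|g-\EE(g\mid\cF_i)|^q$ over each of them is at most $C_q$. Hence
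$$\eta_i:=\|g-\EE(g\mid\cF_i)\|_q\le C_q2^{-i/q}.$$
It follows that $\|M_{k+1}-M_k\|_q\le2\sum_{i\ge0}\eta_i\le C_q$. Burkholder's inequality now gives $\|M_n\|_q\le C_q\sqrt n$. By optional stopping and H\"older's inequality,
$$0=\EE M_{\min(R,n)}\ge(1-p_n)-C_q\sqrt n\,p_n^{1-1/q}.$$
Thus $p_n\ge\min\{1/2,(2C_q\sqrt n)^{-q/(q-1)}\}$. It remains to take $q$ large.
\end{proof}

For the rest of this section let $n\ge e^6$ and
$$l=\big\lceil\sqrt{112\log_2n}\,\big\rceil,\qquad\cD_n=\{\dist(2^jt,\Z)\ge n^{-3}\text{ for }1\le j\le n\}.$$
Then $l\ge11$, $2^{-l^2/8}\le n^{-14}$, $2^l=n^{o(1)}$ and $\PP(\cD_n)\ge1-2n^{-2}$. Call $m$ a {\it reset time} if $m\ge l+2$ and $\xi_{m-l}=\dots=\xi_m=0$.

\begin{prop}\label{prop-quiet}
Let $E\in\cD_n$ be regular and let $m$ be a reset time. Then $|\beta_k|\le n^{-4}$ for all $k\le n$ with $m\le k<m+R_m$.
\end{prop}

\begin{proof}
If $s\notin\Z$ lies in a dyadic interval $I$ with $|I|\le1/2$, then
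\begin{equation}\label{oneside}
g(s)-\frac1{|I|}\int_Ig\le2\min\Big\{1,\frac{|I|}{\dist(s,\Z)}\Big\}.
\end{equation}
Indeed, if $I$ does not touch $\Z$, the oscillation of $g$ on $I$ is at most $|I|/\dist(I,\Z)\le1$, and $\dist(s,\Z)\le2\dist(I,\Z)$. If $I$ touches $\Z$, we use $4\dist(s,\Z)\le|2\sin\pi s|\le2\pi\dist(s,\Z)$. Then $g(s)\le\ln(2\pi|I|)$ and the mean is at least $\ln(4|I|)-1$, so the difference is less than $2$.

Let $k$ be as in the statement. Then $M_{k-m}(2^mt\bmod1)<1$, and \eqref{oneside} gives
$$\sum_{j=m}^{k-1}g_j\le1+2\sum_{i\ge1}\min\{1,n^32^{-i}\}\le5+6\log_2n\le5+9\ln n .$$
We now use induction on $k$. By Lemma \ref{lem-run}, $|\beta_m|\le n^{-14}$. Suppose that $|\beta_j|\le n^{-4}$ for $m\le j<k$. On $\cD_n$ we have $|\sin\theta_j|\ge2n^{-3}$, so \eqref{close} gives
$$2|y_j|\le2|\sin\theta_j|+2|\beta_j|\le e^{g_j}(1+1/n).$$
Therefore $|\beta_k|=|\beta_m|\prod_{j=m}^{k-1}2|y_j|\le n^{-14}\cdot e^5n^9\cdot e\le n^{-4}$.
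\end{proof}

\subsection{Renewal}

\begin{proof}[Proof of Lemma \ref{lem-growth}]
1) We may assume $\varepsilon<1$. Set $m_0'=1$. For $i\ge1$ let $m_i$ be the first reset time greater than $m_{i-1}'$, and let $m_i'=m_i+\min\{R_{m_i},n\}$. These are almost surely finite stopping times for $(\cF_k)$. Define the set of integers
$$\cA=[1,n]\cap\bigcup_{i\ge1}[m_{i-1}',m_i).$$
Then $1\in\cA$ and $\{k\in\cA\}\in\cF_k$.

Cut the digits after $m_{i-1}'$ into groups of length $l+1$. Each group consists of zeros with probability $2^{-l-1}$. So the conditional expectation of $m_i-m_{i-1}'$, given the digits up to $m_{i-1}'$, is at most $(l+1)2^{l+1}$. Given the digits up to $m_i$, the event $R_{m_i}>n$ has probability $p_n$, and it implies $m_i'>n$. Hence $\PP(m_i'\le n)\le(1-p_n)^i$. By Lemma \ref{lem-survive},
\begin{equation}\label{active}
\EE\,\#\cA\le(l+1)2^{l+1}/p_n\le C_\varepsilon n^{1/2+\varepsilon}.
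\end{equation}

We claim that for regular $E\in\cD_n$,
\begin{equation}\label{Sn}
S_n\le1+C\sum_{k\in\cA}\big(2^{Z_k}+2^{Z_{k+1}}\big).
\end{equation}
By Proposition \ref{prop-quiet}, each index $k\le n$ outside $\cA$ has $\rho_k\le n^{-4}$. An index $k\in\cA$ with $k=1$ or $|\beta_k|\le1$ has $\rho_k\le C$. The remaining indices are those in $[2,n]$ with $|\beta_k|>1$. Split them into maximal runs $k+1,\dots,k+\ell$. For each run, either $k=1$, or $\frac12\arsinh1<\rho_k\le\arsinh1$ by \eqref{double}. In both cases $k\in\cA$ and $\rho_k\le C$. So Lemma \ref{lem-large} 2) proves \eqref{Sn}.

Let $V_k=\min\{2^{Z_k},n^2\}$. Then $\EE V_k\le C\ln n$, and $V_k=2^{Z_k}$ for all $k\le n+1$ outside an event of probability at most $2/n$. Both $V_k$ and $V_{k+1}$ are independent of the event $\{k\in\cA\}$. By \eqref{active},
$$\EE\sum_{k\in\cA}(V_k+V_{k+1})\le C_\varepsilon n^{1/2+\varepsilon}\ln n .$$
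Now \eqref{Sn} and Markov's inequality give
$$\PP(S_n>n^{1/2+3\varepsilon})\le C_\varepsilon n^{-\varepsilon}.$$
Apply the Borel--Cantelli lemma along the powers of $2$. Since $S_n$ is nondecreasing, $S_n=O(n^{1/2+3\varepsilon})$ almost surely. As $\varepsilon$ is arbitrary, this proves 1).

2) Let $m=l+3$, with $n$ so large that $m\le n$. Consider the event
$$\{\xi_1=0,\ \xi_2=1,\ \xi_3=\dots=\xi_m=0\}\cap\{R_m>n\}\cap\cD_n .$$
Its probability is at least $2^{-m}p_n-2n^{-2}$, which exceeds $n^{-1/2-\varepsilon}$ for large $n$ by Lemma \ref{lem-survive}. A regular $E$ in this event has $1/4\le t\le3/8$. By Lemma \ref{lem-run}, Proposition \ref{prop-quiet} and \eqref{double}, it also satisfies
$$S_n\le\rho_1+\rho_2+4+n^{-3}\le3\arsinh|\lambda|+5 .$$
Hence it belongs to $F_n$.
\end{proof}

\section{Proof of Theorem \ref{thm-w} and Corollary \ref{cor}}\label{sec-w}

\subsection{Subordinate solutions}\

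For $E\in\cO$, the normal form gives $A_n^{-1}z=\bar\alpha_nz-\beta_n\bar z$ and $B_n^{-1}z=\bar\alpha_nz+\beta_n\bar z$. Recalling that $J$ is multiplication by $i$, we obtain for $n\ge1$
\begin{equation}\label{symmetry}
B_n-A_n^{-1}=A_n-B_n^{-1}=2y_nJ,\qquad A_nJ=JB_n,\qquad B_nJ=JA_n .
\end{equation}
A nonzero real solution $\psi$ of the difference equation $H_w\psi=E\psi$ is {\it subordinate at $+\infty$} if $\sum_{j=0}^L\psi(j)^2/\sum_{j=0}^L\phi(j)^2\to0$ as $L\to\infty$, for every real solution $\phi$ independent of $\psi$. By subordinacy theory, the singular part of $\mu_w$ is carried by energies at which such a solution exists (\cite{G}; see \cite{JL,DF} for the discrete case).

\begin{prop}\label{prop-sub}
If $E\in\cO$ and $H_w\psi=E\psi$ has a solution subordinate at $+\infty$, then $|\beta_n|\to\infty$.
\end{prop}

\begin{proof}
Fix $n\ge1$ and work in the complex coordinate. Define a norm on $\C=\R^2$ by $\|z\|_a^2=\sum_v|\tau_E(v)z|^2$, where $v$ runs through the prefixes of $\sigma^n(a)$ of lengths $0,2,\dots,2^n-2$. Define $\|z\|_b$ in the same way from $\sigma^n(b)$. The matrices in the first sum are products of $A_1$ and $B_1$, and those in the second arise by exchanging $A_1$ and $B_1$. So \eqref{symmetry} gives $\|z\|_b=\|iz\|_a$. If $\varkappa$ is the trace of the quadratic form $\|\cdot\|_a^2$, it follows that
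\begin{equation}\label{iso}
\|z\|_a^2+\|z\|_b^2=\varkappa|z|^2 .
\end{equation}

Let $\psi$ be a real solution, and let $\Psi(j)\in\C$ correspond to $(\psi(j+1),\psi(j))^t$. Normalize $\psi$ by $|\Psi(0)|=1$, and put $z_k=\Psi(k2^n)$. Since $u$ begins with $\sigma^n(abb)$,
$$Q:=\sum_{0\le j<3\cdot2^{n-1}}|\Psi(2j)|^2=\|z_0\|_a^2+\|z_1\|_b^2+\|z_2\|_b^2 .$$
By \eqref{symmetry}, $z_2=z_0+2y_n\,iz_1$. Hence
$$\|z_2\|_a^2\le\big(\|z_0\|_a+2|y_n|\,\|z_1\|_b\big)^2\le(1+4y_n^2)\big(\|z_0\|_a^2+\|z_1\|_b^2\big).$$
We have $e^{-2\rho_n}\le|z_k|\le e^{2\rho_n}$ for $k=0,1,2$. With \eqref{iso} this gives
$$\frac{e^{-4\rho_n}}{1+4y_n^2}\,\varkappa\le Q\le3e^{4\rho_n}\varkappa .$$
These bounds do not depend on $\psi$. Moreover $Q$ is comparable to $\sum_{0\le j<3\cdot2^n}\psi(j)^2$, with constants depending only on $E$ and $\lambda$. If $|\beta_n|$ is bounded along a subsequence, then so are $\rho_n$ and $y_n$. Any two nonzero solutions then have comparable sums along this subsequence, and none is subordinate.
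\end{proof}

\subsection{Proof of Theorem \ref{thm-w}}\

Write $H=H_w$, and let $D(j)$ be the column $(\delta_{j+1},\delta_j)^t$ of vectors in $\ell^2(\Z)$. Since $\delta_{j+1}=(H-\lambda w(j))\delta_j-\delta_{j-1}$, these columns are propagated by the transfer matrices with $E$ replaced by $H$. For even $n$ the words $\sigma^n(a)$ and $\sigma^n(b)$ are palindromes, so $w$ reads $\sigma^n(baab)$ on $(-2^{n+1},2^{n+1}]$. As in Gordon's two-block argument, the identity $A_n+A_n^{-1}=h_nI$ gives
\begin{equation}\label{gordon}
h_n(H)\delta_j=\delta_{j+2^n}+\delta_{j-2^n}\qquad(j=0,1;\ n\text{ even}).
\end{equation}
For even $n$ we also have
\begin{equation}\label{dips}
\begin{aligned}
D(2^{n+1})-D(0)&=(B_n-A_n^{-1})(H)\,D(2^n),\\
D(0)-D(-2^{n+1})&=(A_n-B_n^{-1})(H)\,D(-2^n).
\end{aligned}
\end{equation}

1) On $\partial\cO$ we have $h_n=2$ for all $n\ge2$. By \eqref{gordon}, an eigenvector $\phi$ with such an energy would satisfy $2\phi(j)=\phi(j+2^n)+\phi(j-2^n)\to0$ for $j=0,1$, which is impossible. Thus $\mu_w(\partial\cO)=0$. The measure $\mu_w$ is singular because $|\Sigma|=0$. By Proposition \ref{prop-sub}, $|\beta_n|\to\infty$ for $\mu_w$-a.e.\ $E$.

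For such an $E$ and large $n$, exactly one of $x_n,x_{n+1}$ is less than $-1$, as in the proof of Lemma \ref{lem-large}. So $|x_n|\le1$ for all large $n$ of one parity. Along these $n$ we have $|y_n|\to\infty$ and $h_{n+1}=2-4y_n^2\to-\infty$. On the other hand, \eqref{gordon} gives $\int h_n^2\,d\mu_w=4$ for even $n$. By Fatou's lemma, $\liminf_kh_{2k}^2<\infty$ almost everywhere, so the parity in question is even. Hence $\mu_w$ is carried by the increasing union of the compact sets
$$\cK_m=\{E\in\Sigma:\ h_{n+1}(E)\le-14\text{ for all even }n\ge m\},\qquad m=2,4,6,\dots$$
They are contained in $\cO$, and in $\Sigma_{II}$ by \eqref{spec}.

Let $E\in\cK_m$ and let $n\ge m$ be even. Then $|y_n|\ge2$. By \eqref{constraint}, $x_{n+2}\ge-1$, that is, $|y_{n+1}|\le1$. So $|h_n|=|y_{n+1}/y_n|\le1/|y_n|$. The same bound at $n+2$ gives $|x_{n+2}|\le1/4$, and hence $|y_{n+1}|\ge1/2$. Therefore
$$|y_{n+2}|=2(2y_n^2-1)|y_{n+1}|\ge y_n^2 .$$
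By induction,
\begin{equation}\label{escape}
|h_n|\le|y_n|^{-1}\le r_n:=2^{-2^{(n-m)/2}}\qquad\text{on }\cK_m,\text{ for even }n\ge m .
\end{equation}

Write $h_n(E)=2\cos\vartheta$ with $\vartheta\in[0,\pi]$. Then $|\vartheta-\pi/2|\le r_n$. By Floquet theory, $E$ is an eigenvalue of the Hermitian $2^n\times2^n$ matrix with potential $\lambda\sigma^n(a)$ and boundary phase $e^{i\vartheta}$. This matrix is within $r_n$ in norm of the one with phase $e^{i\pi/2}$, whose eigenvalues are the zeros of $h_n$. Thus
\begin{equation}\label{cover}
\text{every point of $\cK_m$ is within $r_n$ of one of the $2^n$ zeros of $h_n$.}
\end{equation}
For small $r$, the least even $n\ge m$ with $2r_n\le r$ satisfies $2^n\le C_m(\ln r)^2$. This gives the required cover. In particular $\bigcup_m\cK_m$ has packing dimension zero, so the upper local dimension of $\mu_w$ vanishes almost everywhere.

2) The projections $\Pi_m=\chi_{\cK_m}(H)$ tend strongly to the identity. So we may assume that $\psi=\Pi_m\psi$ for some $m$, and that $\|\psi\|=1$. Let $n\ge m$ be even. By \eqref{symmetry}, on $\cK_m$ both matrices in \eqref{dips} have the inverse $-J/(2y_n)$. The matrix $J$ is bounded on the compact set $\cK_m\subset\cO$. By \eqref{dips} and \eqref{escape},
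$$\|\Pi_m\delta_j\|\le C_mr_n\qquad\text{for }j\in\{-2^n,\,-2^n+1,\,2^n,\,2^n+1\}.$$
Hence $\psi_s=e^{-isH}\psi$ is at most $C_mr_n$ in modulus at these four sites, at all times $s$. Only these sites enter the probability current through the ends of $(-2^n,2^n]$, so
$$\Big|\frac{d}{ds}\sum_{-2^n<j\le2^n}|\psi_s(j)|^2\Big|\le C_mr_n^2 .$$
Let $n$ be the largest even integer with $2^n\le L(T)$. For large $T$ and $|s|\le T$ we obtain
$$\sum_{|j|>L(T)}|\psi_s(j)|^2\le\sum_{|j|\ge2^n}|\psi(j)|^2+C_mTe^{-c_m\sqrt{L(T)}}.$$
Both terms tend to zero as $T\to\infty$.
\hfill$\Box$

\subsection{Proof of Corollary \ref{cor}}\

1) We use a Baire category argument in the spirit of \cite{S}. The map $\omega\mapsto\mu_\omega$ is weakly continuous. Let $\mathcal U_k$ be the set of $\omega$ for which there are finitely many open intervals $I_i$ with
$$\sum_i|I_i|^{1/k}<2^{-k},\qquad\mu_\omega\Big(\R\setminus\bigcup_iI_i\Big)<2^{-k}.$$
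This set is open. By Theorem \ref{thm-w} it contains all shifts of $w$, so it is dense. Let $\mathcal V_k$ be the set of $\omega$ such that, for some $r\in(0,1/k)$,
$$\mu_\omega\big(\{E:\mu_\omega([E-r,E+r])\ge r^{1-1/k}\}\big)<2^{-k}.$$
For fixed $r$ the inner inequality defines a closed set of pairs $(\omega,E)$. Hence the left side is upper semicontinuous in $\omega$, and $\mathcal V_k$ is open. By Theorem \ref{thm-dim} it has full measure, so it is dense.

Let $\omega\in\bigcap_{k\ge2}(\mathcal U_k\cap\mathcal V_k)$. By the Borel--Cantelli lemma, $\mu_\omega$ is carried by a set of Hausdorff dimension zero, and its upper local dimension is at least $1$ almost everywhere. This proves 1).

2) By \eqref{trace}, every zero of $h_n$ with $n\ge2$ lies in $\cO$. At such a zero $x_n=0$ and $\alpha_{n+2}=1$. By \eqref{key}, $\sin\theta_n\ne0$ and $\cos4\theta_n=1$, so $t$ is an odd multiple of $2^{-n-1}$. The values of $N$ at a zero of $h_n$ and at a zero of $h_{n+2}$ therefore differ by at least $2^{-n-3}$. Fix a nonempty $\cK_m$ and a point $E\in\cK_m$. By \eqref{cover}, $\nu([E-r_n,E+r_n])\ge2^{-n-3}$ for all even $n\ge m$. Choosing the least such $n$ with $r_n\le r$ gives the lower bound.

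For the upper bound it suffices to show that $\nu([E-r^2,E+r^2])\le C(\ln r)^{-2}$ for $E\in\Sigma$ and small $r$. On $\cO$ the function $y_1^2=(2-h_2)/4$ is comparable to $\dist(\cdot,\partial\cO)$. By \eqref{close} and the continuity of $t$, the $2r$-neighborhood of $\partial\cO$ has $\nu$-measure at most $C\sqrt r$. So we may assume that $\dist(E,\partial\cO)\ge r$. Then \eqref{Lambda} and Lemma \ref{lem-large} 1) give
$$\Lambda(E,\ell)\le Cr^{-1/2}e^{C\sqrt\ell}$$
(compare \cite[Theorem 1.1]{LQY}). Take $\ell=\lfloor c(\ln r)^2\rfloor$ with $c$ small, so that $\Lambda(E,\ell)\le r^{-2/3}$. By \eqref{perturb}, $\|\tau_{E+ir}(v)\|\le1/r$ for all subwords $v$ of $u$ of length $\ell$. The Lyapunov exponent $\gamma$ thus satisfies $\gamma(E+ir)\le\ell^{-1}\ln(1/r)$. By the Thouless formula $\gamma(z)=\int\ln|z-x|\,d\nu(x)$ (see \cite{DF}) and $\gamma(E)\ge0$,
$$\gamma(E+ir)\ge\frac12\int\ln\Big(1+\frac{r^2}{(x-E)^2}\Big)d\nu(x)\ge\nu([E-r^2,E+r^2])\ln\frac1r .$$
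Hence $\nu([E-r^2,E+r^2])\le1/\ell$, as required.
\hfill$\Box$

\end{document}
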